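# The Calabi flow on toric surfaces exists for all time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Calabi flow starting from any torus-invariant Kähler metric on any compact toric surface exists for all time. If the Kähler class contains an extremal metric, the modified flow converges exponentially. No assumption is made on the class, the initial energy or the Sobolev constant. We also prove long-time existence for every Kähler surface whose Killing fields have no common zero. One ingredient is an analogue of the Bondi mass in all dimensions.

## 1. Introduction

The Calabi flow is $\partial_t\omega=i\partial\bar\partial S(\omega)$, where $S$ is the scalar curvature. Chen conjectured that it exists for all time. Donaldson [D2] conjectured that it then converges whenever the class contains a canonical metric. Both statements hold on Riemann surfaces [Chr, Ch], while a recent preprint [O] constructs a finite-time singularity on $\mathbb{CP}^{10}$. Complex dimension two is the critical case, since there the Calabi energy $\int S^2$ is scale invariant.

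The best previous results on surfaces are the following.

* Feng and Huang [FH] proved existence and convergence for $T^2$-invariant metrics on $\mathbb C^2/(\mathbb Z^2+i\mathbb Z^2)$. They identified non-collapsing as the remaining obstacle on toric varieties.
* Chen and He [CH2] treated toric Fano surfaces under an energy bound and a positivity condition. On general toric surfaces there were a conditional extension theorem [H] and interior estimates [CHS].
* The flow extends while $S$ is bounded (Chen–Cheng [CC]), or bounded in $L^p$ for some $p>2$ (Li–Zhang–Zheng [LZZ]).
* Li, Wang and Zheng [LWZ1] proved that the flow extends while the Sobolev constant is bounded. This gives long-time existence in classes $\Omega$ with $c_1\cdot\Omega>0$ and $c_1^2>\frac23(c_1\cdot\Omega)^2/\Omega^2$, for initial energy below an explicit threshold. The limits of these flows are studied in [LWZ2].

**Theorem A.** *Let $(X,\omega_0)$ be a compact connected Kähler surface. Suppose that either*

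1. *$\omega_0$ is toric, or*
2. *$\omega_0$ is invariant under a compact connected group $G$ of automorphisms whose fixed set $X^G$ is empty.*

*Then the Calabi flow starting at $\omega_0$ is smooth for all $t\ge0$.*

*Suppose moreover that $[\omega_0]$ contains a metric of constant scalar curvature or, in case 1, an extremal metric. Then the curvature is uniformly bounded, and the flow, modified by the extremal vector field, converges exponentially to such a metric.*

An isometric torus action with a fixed point is Hamiltonian [F]. So **Chen's conjecture holds for every Kähler surface with an effective isometric $T^2$-action**. It also holds if there is one nowhere vanishing Killing field. The two-dimensional theorem of [FH] is a special case of case 2.

Theorem A also verifies the hypothesis of Székelyhidi's theorem [Sz] on every polarized toric surface. Thus the toric flow minimizes the Calabi functional, stable or not, and the infimum equals Donaldson's lower bound by normalized Futaki invariants. We do not settle Chen's conjecture for surfaces without symmetry.

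The proof uses a local form of the following result. For $n=1$ and $\alpha=\frac12$ the quantity is the Bondi mass used by Chruściel. The lack of a higher-dimensional analogue was noted in [Ch].

**Theorem B.** *Let $X$ be a compact $n$-dimensional Kähler manifold with a Ricci-flat Kähler metric $\omega_*$. For $0<\alpha\le\frac1{n+1}$, the integral $\int_X(\omega^n/\omega_*^n)^\alpha\,\omega^n$ is nonincreasing along every Calabi flow.*

**Outline.** Section 2 shows that singularities can occur only at fixed points. Sections 4 and 5 give compactness and rigidity for blow-ups at a vertex of the moment polygon, with no non-collapsing assumption. Section 6 shows that the limiting metric at a finite singular time is asymptotically Euclidean at each vertex. Section 7 shows that no Calabi energy concentrates at or below the parabolic scale. Section 8 derives the contradiction.

### Conventions and quoted results

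We write $dd^c=i\partial\bar\partial$, $\Delta=\operatorname{tr}_\omega dd^c$ and $R=2|Rm|$, so that $|S|,|Ric|\le R$ on a surface. Constants are independent of the sequence index $j$, which we often omit. We use the following facts.

* The flow exists uniquely for a short time and extends while the curvature is bounded [CH1].
* It decreases $\int S^2$ and the K-energy. On a surface, $\int(|Rm|^2-S^2)$ depends only on the class [Ca]. Hence $\int R^2$ stays bounded.
* It does not increase Mabuchi distances [CaC]. The entropy $\int\log(\omega^2/\omega_0^2)\,\omega^2$ differs from the K-energy by a term that is bounded on Mabuchi-bounded sets [BDL].
* If $R\le\lambda$ on $X\times[t-\lambda^{-2},t]$, then $|\nabla Rm|\le C\lambda^{3/2}$ at time $t$ ([St]; see also [FH]).
* Suppose the class contains an extremal metric, $\omega_0$ is invariant under the extremal Killing field, and $S$ is uniformly bounded along the flow. Then the modified flow converges exponentially to an extremal metric [LZZ, Theorem 1.3].

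Let $T$ be the maximal existence time. Assume that $T<\infty$, or that the extra hypothesis of Theorem A holds. It suffices to bound the curvature on $[0,T)$. If it is unbounded, there are $t_j\to T$ and $p_j\in X$ such that, at time $t_j$,
$$
\lambda_j:=\max_XR=R(p_j)\to\infty,\qquad |\nabla Rm|\le C\lambda_j^{3/2}. \tag{1.1}
$$
We show that this is impossible. If $T<\infty$ or a constant scalar curvature metric exists, the flow stays in a Mabuchi-bounded set, so its entropy is bounded.

## 2. Estimates away from the fixed points

Let $\omega_0$ be a fixed Kähler metric and put $F=\log(\omega^2/\omega_0^2)$. Each of the functions $h=F$, $\log\operatorname{tr}_\omega\omega_0$, $\log\operatorname{tr}_{\omega_0}\omega$ satisfies
$$
dd^ch\ge-R\,\omega-C\omega_0. \tag{2.1}
$$
For $F$ this is the formula for the Ricci form. For the traces it is the usual lower bound for $dd^c\log|s|^2$ by curvature, applied to the identity section $s$ of $T^*X\otimes TX$.

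**Lemma 2.1.** *Let $\omega_0,\omega_j$ be Kähler metrics on an open surface, all invariant under one nowhere vanishing real holomorphic vector field. Suppose that $\int R_j^2\,\omega_j^2$ is bounded, and that $\operatorname{tr}_{\omega_0}\omega_j$ and $\operatorname{tr}_{\omega_j}\omega_0$ are bounded in $L^p_{loc}(\omega_0^2)$ for every $p<\infty$.*

*(a) The $\omega_j$ are uniformly equivalent to $\omega_0$ on compact sets.*

*(b) If $p_j$ stays in a compact set, $R_j(p_j)\ge\lambda_j/2$ and $|\nabla Rm_j|\le C\lambda_j^{3/2}$, then $\lambda_j$ is bounded.*

*Proof.* (a) Let $h$ be the logarithm of either trace. By (2.1), $\Delta_{\omega_0}h\ge-R\operatorname{tr}_{\omega_0}\omega-C$. The right side is bounded in $L^{7/4}_{loc}$, since $Re^{F/2}$ is bounded in $L^2$. In flow-box coordinates this is a uniformly elliptic inequality in three real variables. As $7/4>3/2$, local boundedness of subsolutions [GT, Theorem 8.17] gives $h\le C$.

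(b) If $\lambda_j\to\infty$, then $R_j\ge\lambda_j/4$ on a tube of radius $c\lambda_j^{-1/2}$ about an orbit segment of fixed length. Hence $\int R_j^2\ge c\lambda_j^{1/2}$, a contradiction. ∎

The next proof adapts the auxiliary Monge–Ampère equation of Chen–Cheng [CC].

**Proposition 2.2.** *Let $G$ be a compact connected group of holomorphic isometries of a compact Kähler surface $(X,\omega_0)$. Let $\omega_j\in[\omega_0]$ be $G$-invariant, with bounded entropy and bounded Calabi energy. Then the conclusions of Lemma 2.1 hold on $X\setminus X^G$.*

*Proof.* Write $\omega=\omega_0+dd^c\phi$ with $\sup\phi=0$. The entropy bound, Young's inequality and the uniform bound $\int e^{-c\phi}\omega_0^2\le C$ give $\int(-\phi)\,\omega^2\le C$. Let $h$ be $F$ or $\log\operatorname{tr}_\omega\omega_0$. Then
$$
\int h_+\,\omega^2\le C,\qquad \Delta h\ge-2R-C_0\operatorname{tr}_\omega\omega_0 .
$$

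Fix a large $A$ and put $B=A+C_0$. There is $k=k(A)$ such that $\{h-B\phi>k\}$ has $\omega^2$-measure at most $B^{-2}$. So we can choose a smooth invariant $f>0$ with $f>R+B$ on $\{h-B\phi\ge k+1\}$ and with $\int f^2\omega^2$ bounded independently of $A$. By Yau's theorem there is an invariant Kähler form $\vartheta=A\omega_0+dd^c\psi$, with $\sup\psi=0$, such that
$$
\vartheta^2=f^2\omega^2+c_A\,\omega_0^2,\qquad c_A\ge A^2-C .
$$
Since $\operatorname{tr}_\omega\vartheta\ge2f$, we have $\Delta(h+\psi-B\phi)\ge2(f-R-B)$. At a maximum point of $h+\psi-B\phi$ it follows that $h-B\phi<k+1$. Therefore
$$
h\le k+1-\psi\quad\text{on }X. \tag{2.2}
$$

Let $\vartheta_\infty$ be any weak limit of the $\vartheta_j$. By the arithmetic–geometric mean inequality, $\vartheta_\infty\wedge\omega_0\ge(A-C/A)\,\omega_0^2$. This measure has total mass $A\int\omega_0^2$, so its singular part has mass at most $C/A$.

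Suppose $\vartheta_\infty$ has Lelong number $\nu>0$ at a point outside $X^G$. By Siu's theorem, the set where the Lelong number is at least $\nu$ is analytic. It contains an infinite orbit, hence a compact curve $D$, and $\vartheta_\infty\ge c\nu[D]$. Areas of compact curves are bounded below, so $\nu\le C/A$.

By Skoda's integrability theorem and the semicontinuity theorem of Demailly–Kollár [DK], $e^{-\psi_j}$ is bounded in $L^p_{loc}(X\setminus X^G)$ once $A\ge A(p)$. By (2.2), $e^F$ and $\operatorname{tr}_\omega\omega_0$ are bounded in every $L^p_{loc}$ there. So is their product, which is $\operatorname{tr}_{\omega_0}\omega$. Lemma 2.1 now applies near each point outside $X^G$. ∎

If $X^G$ is empty, this contradicts (1.1). **This proves case 2 of Theorem A.**

## 3. Toric preliminaries

We use the Guillemin–Abreu formalism [A, D1]. Let $P=\bigcap\{\ell_m\ge0\}$ be the Delzant polygon, where the $\ell_m$ have primitive integral linear parts. A toric metric is given by a convex *potential*
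$$
u=\sum\ell_m\log\ell_m+(\text{a smooth function on }P).
$$
Put
$$
a=(D^2u)^{-1},\qquad w=\det a,\qquad \xi=\nabla u,\qquad \varphi(\xi)=x\cdot\xi-u .
$$
In holomorphic coordinates $\zeta_k$ with $\xi_k=2\operatorname{Re}\zeta_k$, the metric is $D^2_\xi\varphi=a$. The volume measure is a constant multiple of $dx=w\,d\xi$. On invariant functions, $\Delta=u_{kl}\partial_{\xi_k}\partial_{\xi_l}$. The curvature tensor, with two indices raised, is $-\partial_{x_m}\partial_{x_n}a^{kl}$. Also
$$
Ric=-D_\xi^2\log w,\qquad S=-\partial_{x_k}\partial_{x_l}a^{kl}.
$$

With the lattice measure on $\partial P$, Donaldson's formula [D1] reads
$$
\int_Pa^{kl}f_{kl}=\int_{\partial P}f-\int_PSf . \tag{3.1}
$$
It holds if $f\in C^2(P)$ or $f$ is a potential. Up to an additive constant the flow is $\partial_tu=-S$. This is the $L^2(P)$ gradient flow of the convex functional
$$
\mathcal M(u)=-\int_P\log\det D^2u+\int_{\partial P}u .
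$$

**Lemma 3.1.** *If $f\ge0$ and $u-f$ is convex and continuous on $P$, then*
$$
\int_{\partial P}f\le2\,|\{f>0\}|+\int_PSf .
$$

*Proof.* Approximate $\psi=u-f$ by smooth convex functions, by dilating and mollifying. The Alexandrov Hessian of $\psi$ equals $D^2u$ almost everywhere on $\{f=0\}$. So (3.1) and Fatou's lemma give $2|\{f=0\}|\le\int_{\partial P}\psi-\int S\psi$. Subtract this from $2|P|=\int_{\partial P}u-\int Su$. ∎

The next lemma is Donaldson's concavity estimate along lines [D3], with one extra term retained.

**Lemma 3.2.** *Let $(s,\tau)$ be linear coordinates. Put $\theta=1/u_{ss}$, $h=a^{\tau\tau}$ and $\kappa=a^{s\tau}/h$. Then, with $'=\partial_s$,*
$$
D^2u=\frac{d\tau^2}{h}+\frac{(ds-\kappa\,d\tau)^2}{\theta},\qquad \theta''\le R-2h(\kappa')^2 .
$$

*Proof.* The first formula is linear algebra. For $\nu=ds-\kappa\,d\tau$ we have $\theta=a(\nu,\nu)$ and $a(\nu,d\tau)=0$. Differentiating gives $\theta'=a'(\nu,\nu)$ and $a'(\nu,d\tau)=h\kappa'$. Hence $\theta''=a''(\nu,\nu)-2h(\kappa')^2$. The first term is a curvature component, bounded by $R\,u_{ss}\,a(\nu,\nu)=R$. ∎

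We also need the Alexandrov area inequality. If $D^2_\xi\Phi\le0$ on a set $\mathcal C$, then
$$
|\nabla\Phi(\mathcal C)|\le\int_{\mathcal C}\det D^2_\xi\Phi\,d\xi\le\frac14\int_{\mathcal C}(\Delta\Phi)^2\,dx. \tag{3.2}
$$

**Blow-ups.** Fix a vertex. Choose coordinates so that $P\subset Q=[0,\infty)^2$ and $P$ agrees with $Q$ near $0$. Put
$$
\tau=x_1+x_2,\qquad Q_r=Q\cap\{\tau\le r\}.
$$
The corresponding chart is $\mathbb C^2$, with $|z_k|^2=e^{\xi_k}$. Write $\omega_E$ for its Euclidean metric, and $u_E=\sum x_k\log x_k$ for the flat potential.

The function $u^\rho(x)=\rho^{-1}u(\rho x)$ is a potential on $P/\rho$ for the metric $\omega/\rho$. The $L^2$ norms of $S$ and $R$ are unchanged by this scaling. Adding an affine function only rescales the $z_k$.

A *blow-up sequence* is a sequence $u_j=\tilde u_j^{\rho_j}+(\text{affine})$, where $\rho_j\to0$ and the $\tilde u_j$ are potentials on $P$ with $\int R^2dx\le E$ for a fixed $E>0$. We write $u_j\rightsquigarrow u_E$ if, after adding affine functions, $u_j\to u_E$ locally uniformly on the interior $Q^\circ$.

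Apply (3.1) to $f=(4r-x_1-2x_2)_+^3+(4r-2x_1-x_2)_+^3$. For any blow-up sequence and large $j$ this gives
$$
\int_{Q_r}\operatorname{tr}a_j\,dx\le C(r). \tag{3.3}
$$

## 4. Compactness of blow-ups

**Proposition 4.1.** *Let a blow-up sequence $u_j$ converge locally uniformly on $Q^\circ$ to $u_\infty$, where $u_\infty(x)/|x|\to\infty$ as $|x|\to\infty$.*

*(a) The $a_j$ converge locally uniformly on $Q^\circ$ to a positive definite limit, equal to $(D^2u_\infty)^{-1}$.*

*Suppose also that $u_\infty=\sum\gamma_k^{-1}x_k\log x_k+(\text{affine})$, with $\gamma_k>0$.*

*(b) Then $\gamma_1=\gamma_2=1$, and the $\omega_j$ are uniformly equivalent to $\omega_E$ on compact subsets of $\mathbb C^2\setminus0$.*

*(c) For $0<r<r'$ and large $j$, the region $Q\cap\{r\le\tau\le r'\}$ has its preimage in a fixed compact subset of $\mathbb C^2\setminus0$, and the $u_j$ are uniformly bounded on it.*

*Proof.* By superlinearity, the Legendre transforms $\varphi_j$ converge locally uniformly on $\mathbb R^2$ to a finite function $\varphi_\infty$. They increase in each variable. So they are bounded above on the half-strip $\Sigma=\{|\xi_1|\le N,\ \xi_2\le N\}$, where $N>1$ is arbitrary.

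**Step 1: a lower bound for the metric.** We claim that for every $\varepsilon>0$,
$$
u_{11}+e^{\xi_2}u_{22}\le C_\varepsilon e^{-\varepsilon\xi_2}\quad\text{on }\Sigma. \tag{4.1}
$$
Take $A>\max(2,E/\varepsilon)$, and set
$$
Y_1=[1,2]\times\left[\tfrac\varepsilon{2A},\tfrac\varepsilon A\right],\qquad Y_2=Y_1+e_2/A .
$$
Fix $k\in\{1,2\}$. Put $b=\log(1+e^{\xi_k})$ and $\Phi=\log u_{kk}+b-A\varphi$. Since $u_{kk}=|d\zeta_k|^2$, Bochner's formula gives $\Delta\log u_{kk}\ge-R$. Thus
$$
\Delta\Phi\ge b''u_{kk}-2A-R .
$$

For $y\in Y_k$ and large $j$, the function $\Phi+Ay\cdot\xi$ tends to $-\infty$ as $|\xi|\to\infty$. To see this, fix $j$ and let $\ell_m$ now define $P/\rho_j$. The form of $u$ gives, with constants depending on $j$,
$$
e^{A(y'\cdot\xi-\varphi)}\asymp\prod_m\ell_m(x)^{A\ell_m(y')},\qquad u_{kk}\lesssim\sum_{\partial_k\ell_m\ne0}\frac1{\ell_m(x)} .
$$
For $y'=y$ and $y'=y+e_k/A$, every exponent is positive, and it exceeds $1$ whenever $\partial_k\ell_m\neq0$.

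Let $\mathcal C$ be the set of maximum points of these functions, as $y$ ranges over $Y_k$. If $b''u_{kk}\ge2A$ on all of $\mathcal C$, then $-R\le\Delta\Phi\le0$ there. Then (3.2) gives $A\varepsilon/2\le E/4$, which is false. So for some $y\in Y_k$ the maximum is attained where $u_{kk}\le2A/b''$. At that point
$$
\begin{aligned}
\Phi+Ay\cdot\xi&\le C+\max(-\xi_k,2\xi_k)+A(y\cdot\xi-\varphi)\\
&\le C+A\max\{u(y-e_k/A),\,u(y+2e_k/A)\}\le C,
\end{aligned}
$$
because these two points lie in a fixed compact subset of $Q^\circ$. Hence $\log u_{kk}\le C+A\varphi-Ay\cdot\xi$ everywhere, which implies (4.1).

**Step 2: the interior.** On compact subsets of the $\xi$-plane, (4.1) gives $a\ge c$, and so $|a|\le Cw$. The gradients $x=\nabla\varphi_j$ are bounded there. By (3.3), $\int w^{3/2}d\xi=\int\sqrt w\,dx\le C$. Therefore
$$
|D^2_\xi\log w|\le R|a|\le C\,(R\sqrt w)\sqrt w
$$
is bounded in $L^{6/5}_{loc}(d\xi)$. By Sobolev embedding, the $\log w_j$ are precompact in $C^0_{loc}$.

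So $a$ and $a^{-1}$ are locally bounded, and $w_j\to\det D^2\varphi_\infty$ locally uniformly. On compact subsets of $Q^\circ$ we now have $|D_x^2a|\le CR$. Thus $a_j$ is bounded in $W^{2,2}_{loc}(Q^\circ)$, and (a) follows.

**Step 3: the volume form along good lines.** Under the extra hypothesis, $\varphi_\infty=\sum c_ke^{\gamma_k\xi_k}+\text{const}$. So $\log w_j\to\gamma_1\xi_1+\gamma_2\xi_2+\text{const}$. Write $\gamma=\gamma_2$.

For each $j$ choose a line $\xi_1=\beta_j\in[N-1,N]$ on which $\int R^2w\,d\xi_2\le E$. Put $L(s)=\log w(\beta_j,s)$. Since $a^{22}=wu_{11}$, estimate (4.1) gives
$$
|L''|\le Ra^{22}\le C\,(R\sqrt w)\,e^{L/2-\gamma s/8}\qquad(s\le N). \tag{4.2}
$$
In particular $L''$ is bounded in $L^2_{loc}$, so $L'\to\gamma$ locally uniformly as $j\to\infty$.

Fix $s_0<0$. For large $j$ we have $L'(s_0)\ge3\gamma/4$ and $L(s_0)\le C+\gamma s_0$, with $C$ independent of $s_0$. On any interval $[s_1,s_0]$ where $L'\ge\gamma/2$, we have $L(s)\le C+\gamma s/2$. Then (4.2) and Cauchy–Schwarz give
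$$
\int_{s_1}^{s}|L''|\le Ce^{\gamma s/8}\qquad(s_1\le s\le s_0).
$$
Choose $s_0$ with $Ce^{\gamma s_0/8}<\gamma/4$. By continuity, $L'\ge\gamma/2$ on all of $(-\infty,s_0]$.

Smoothness of $\omega_j$ across $z_2=0$ gives $L'(-\infty)=1$. Hence $|L'(s)-1|\le Ce^{\gamma s/8}$. Letting $j\to\infty$ and then $s\to-\infty$ shows that $\gamma=1$. It also follows that
$$
F=\log(\omega^2/\omega_E^2)=\log w-\xi_1-\xi_2
$$
is uniformly bounded on the part of the line in $\Sigma$. The same holds on a line with $\xi_1\in[-N,-N+1]$.

**Step 4: the edges.** Let $\Sigma'\subset\Sigma$ be the half-strip between these two lines. Then $F$ is uniformly bounded on $\partial\Sigma'$. For $p\in[-E/\varepsilon,E/\varepsilon]\times[\varepsilon/2,\varepsilon]$, the function $F+p\cdot\xi$ attains its maximum on $\Sigma'$. These slopes fill an area $E$, and $\Delta F=-S$. By (3.2), the maxima cannot all be interior. Thus $F\le C_\varepsilon-\varepsilon\xi_2$ on $\Sigma'$.

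Together with (4.1), this bounds $e^F$ and $\operatorname{tr}_\omega\omega_E=\sum e^{\xi_k}u_{kk}$ by $C_\varepsilon|z_2|^{-2\varepsilon}$, locally in $\{z_1\ne0\}$. Exchanging the indices and applying Lemma 2.1 proves (b).

By (b), the moment maps are uniformly Lipschitz on compact subsets of $\mathbb C^2\setminus0$. So they converge uniformly there to $(c_1|z_1|^2,c_2|z_2|^2)$. Since $\tau$ increases along rays in $\mathbb C^2$, the first claim of (c) follows. Near $\{z_k=0\}\setminus 0$ we have $x_k=\int_{-\infty}^{\xi_k}a^{kk}\le Ce^{\xi_k}$. So $\varphi$ and $x\cdot\xi$ are bounded, and hence so is $u$. ∎

## 5. Rigidity

Call a blow-up sequence *asymptotically flat* if $\int_KR_j^2\,dx\to0$ for every compact $K\subset Q\setminus0$. Curvature may still concentrate at the vertex. By Cauchy–Schwarz, however, $\int_{Q_r}R_j\,dx\to0$ for every $r$.

**Proposition 5.1.** *If an asymptotically flat sequence $u_j$ is uniformly bounded on some open disc in $Q^\circ$, then $u_j\rightsquigarrow u_E$.*

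*Proof.* We may pass to subsequences. By Fubini, any line is a limit of parallel lines, one for each $j$, along which $\int R_j\to0$ on bounded segments. Let $v$ be their direction. By Lemma 3.2, on such a segment $\theta=1/D^2u_j(v,v)$ is positive and differs from a concave function by $o(1)$.

*Local boundedness.* Join the centre of the disc to a point $q\in Q^\circ$, and extend the segment slightly past $q$. On each approximating line, the mean value theorem gives a point of the concentric half-size disc where $\theta\ge c$. By almost concavity and positivity, $\theta\ge c'$ from there to a point $q_j\to q$. So $u_j(q_j)$ is bounded. As $q$ is arbitrary, convexity shows that $u_j$ is locally bounded on $Q^\circ$. Pass to a limit $u_\infty$.

*Superlinearity.* Let $v$ be a unit vector with $v_1,v_2\ge-\frac1{10}$. Consider approximating lines for the line through $(1,1)$ in direction $v$, chosen to avoid $0$. Followed backwards, they leave $Q$ within distance $3$, through an edge $x_k=0$ with $v_k\ge\frac16$. At the exit point $\theta=0$ and $\theta'=1/v_k$. By Lemma 3.2, for large $j$ the function $\theta$ is at most $7$ times the distance from that point. In the limit,
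$$
\frac{d^2}{ds^2}\,u_\infty\big((1,1)+sv\big)\ge\frac1{7(s+3)}
$$
for as long as the ray stays in $Q^\circ$. Every distant point of $Q^\circ$ lies on such a ray, so $u_\infty$ is superlinear.

*Identification.* By Proposition 4.1(a), $a_j\to a$ and $D^2a_j\to0$ in $L^2_{loc}$. So $a$ is affine in $x$. The map $\nabla u_\infty:Q^\circ\to\mathbb R^2$ is a diffeomorphism. Hence the affine vector fields $\partial_{\xi_k}=\sum_la^{kl}\partial_{x_l}$ are complete on $Q^\circ$, and so they are tangent to both axes. Thus $a^{kl}=c_{kl}x_l$, and symmetry forces $a=\operatorname{diag}(\gamma_1x_1,\gamma_2x_2)$. Proposition 4.1(b) gives $\gamma_k=1$. ∎

Let $d(u)$ be the sup-norm distance from $u-u_E$ to the affine functions, on the disc of radius $\frac12$ about $(1,1)$. Then $d(u^\rho)$ is continuous in $\rho$. For asymptotically flat sequences, Proposition 5.1 says
$$
d(u_j)\text{ bounded}\ \Longrightarrow\ u_j\rightsquigarrow u_E\ \Longrightarrow\ d(u_j)\to0. \tag{5.1}
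$$

**Proposition 5.2.** *Let $u_j\rightsquigarrow u_E$ be a blow-up sequence with $\int_{Q_r}S_j^2\to0$ for every $r$. Then $u_j^{\rho_j}\rightsquigarrow u_E$ for every sequence $0<\rho_j\le1$.*

*Proof.* Pass to a subsequence along which $R_j^2\,dx$ converges weakly to a finite measure on $Q$. Replace $u_j$ by $u_j^{r_j}$, with $r_j\to\infty$ sufficiently slowly. This preserves the hypotheses and makes the sequence asymptotically flat. Normalize so that $u_j\to u_E$.

Let $\Gamma$ be the Chern connection matrix in the coordinates $z$, and let $\Theta=\bar\partial\Gamma$. Bochner's formula gives
$$
\Delta\sum|dz_k|^2\ge\sum|\nabla dz_k|^2-R\sum|dz_k|^2 .
$$
Integrating against a cutoff and using Proposition 4.1(b), we see that $\Gamma$ is bounded in $L^2_{loc}(\mathbb C^2\setminus0)$.

Let $\chi\ge0$ be a compactly supported cutoff equal to $1$ on a large ball. We have
$$
\operatorname{tr}\Theta\wedge\operatorname{tr}\Theta=\bar\partial(\operatorname{tr}\Gamma\wedge\operatorname{tr}\Theta),\qquad \operatorname{tr}(\Theta\wedge\Theta)=\bar\partial\operatorname{tr}(\Gamma\wedge\Theta).
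$$
By Stokes' theorem, the integrals of these forms against $\chi$ are $O(\|R\|_{L^2(\operatorname{supp}d\chi)})$, which tends to $0$. The forms are constant multiples of $(S^2-|Ric|^2)\omega^2$ and $(|Ric|^2-|Rm|^2)\omega^2$. Hence $\int_{Q_r}R_j^2\to0$ for every $r$.

So every sequence $u_j^{\rho_j}$ with $\rho_j\le1$ is asymptotically flat. Suppose $d(u_j^{\rho_j})\ge\varepsilon>0$ along a subsequence. Since $d(u_j)\to0$, there are intermediate scales at which $d=\varepsilon$, contradicting (5.1). Thus $d(u_j^{\rho_j})\to0$, and (5.1) finishes the proof. ∎

## 6. The Bondi mass and the tangent cone

### Proof of Theorem B, with a cutoff

Work on an open subset of a Kähler $n$-fold carrying a fixed volume form $\Omega$ with zero Ricci form. Put $F=\log(\omega^n/\Omega)$ and $f=e^{\alpha F}$. Then $Ric=-dd^cF$ and $\partial_tF=\Delta S$. Let $\eta$ be a fixed smooth function of compact support. By the Bianchi identity,
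$$
\begin{aligned}
\frac1{1+\alpha}\frac d{dt}\int\eta^2f\,\omega^n&=\int\eta^2f\,\Delta S\,\omega^n=\int\langle Ric,dd^c(\eta^2f)\rangle\,\omega^n\\
&=\int\eta^2f\big(-\alpha|Ric|^2+\alpha^2Ric(\partial F,\bar\partial F)\big)\,\omega^n+\mathcal E,
\end{aligned}\tag{6.1}
$$
where $|\mathcal E|\le C\int f\,|Ric|\,(|dd^c\eta^2|+|\partial\eta^2||\partial F|)\,\omega^n$.

For a compactly supported $(0,1)$-form $\beta$ and the weight $e^{-\alpha F}$, the Bochner–Kodaira inequality is
$$
\|\bar\partial\beta\|^2+\|\bar\partial^*\beta\|^2\ge\int(Ric+\alpha\,dd^cF)(\beta,\beta)\,e^{-\alpha F}\omega^n .
$$
Here $Ric+\alpha\,dd^cF=(1-\alpha)Ric$. Take $\beta=\eta f\bar\partial F$. Then $\bar\partial\beta=f\,\bar\partial\eta\wedge\bar\partial F$ and $\bar\partial^*\beta=f(\eta S-\langle\partial\eta,\partial F\rangle)$. Therefore
$$
(1-\alpha)\int\eta^2f\,Ric(\partial F,\bar\partial F)\,\omega^n\le\int f\Big(|\eta S-\langle\partial\eta,\partial F\rangle|^2+|\bar\partial\eta\wedge\bar\partial F|^2\Big)\omega^n. \tag{6.2}
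$$
Insert this in (6.1). The terms without derivatives of $\eta$ are
$$
\alpha\int\eta^2f\Big(\frac{\alpha}{1-\alpha}S^2-|Ric|^2\Big)\omega^n .
$$
This is nonpositive for $\alpha\le\frac1{n+1}$, since $S^2\le n|Ric|^2$. Taking $\eta=1$ on $X$ proves Theorem B. ∎

### The limit at a finite singular time

Return to the toric flow. Until the end of Section 7, assume $T<\infty$. Since $\|S\|_2$ is bounded, there is a convex function $u_T$ with
$$
\|u(t)-u_T\|_{L^2(P)}\le C(T-t). \tag{6.3}
$$
By Proposition 2.2, the metrics $\omega(t)$ are uniformly equivalent to $\omega_E$ on compact subsets of $\mathbb C^2\setminus0$. In particular $u(t)\to u_T$ in $C^1_{loc}(P^\circ)$.

Apply (6.1) and (6.2) with $\Omega=\omega_E^2$, $\alpha=\frac13$, and $\eta=1$ on the unit polydisc. Near $\operatorname{supp}d\eta$ the function $F$ is bounded, and $\Delta F=-S$ bounds $\partial F$ in $L^2$. So all terms involving derivatives of $\eta$ are bounded. Hence $\int e^{4F/3}\omega_E^2\le C$ over the polydisc, for all $t<T$. Hölder's inequality then bounds $\int|z_k|^{-1/4}\omega^2$ over the polydisc.

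On the boundary of the polydisc some $\xi_k$ vanishes, and there $x_k=\int_{-\infty}^0a^{kk}d\xi_k\ge c$. So the moment image of the polydisc contains a fixed triangle $Q_{r_0}$. By Fatou's lemma,
$$
\int_{Q_{r_0}}e^{|\partial_ku_T|/8}\,dx<\infty\qquad(k=1,2). \tag{6.4}
$$

**Proposition 6.1.** *We have $u_T^\rho\rightsquigarrow u_E$ as $\rho\to0$. If $l_\rho$ is the tangent plane of $u_T$ at $(\rho/3,\rho/3)$, then $|u_T-l_\rho|\le C\rho$ in the interior of $Q_\rho$, for all small $\rho$.*

*Proof.* **Approximation.** Choose times tending to $T$ along which $R^2dx$ converges weakly to a finite measure $\mu$. Then $\mu(Q_r\setminus0)\to0$ as $r\to0$. So, given any $\rho_j\to0$, we can choose $t_j$ among these times such that $u_j=u(t_j)^{\rho_j}$ is asymptotically flat and $u_j-u_T^{\rho_j}\to0$ in $C^1_{loc}(Q^\circ)$.

Thus (5.1) holds for every sequence $u_T^{\rho_j}$. By continuity of $d(u_T^\rho)$, the first claim follows once we find a single sequence $\rho_j\to0$ with $d(u_T^{\rho_j})$ bounded.

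**Radial control.** Write $x=\tau e$, with $e=(q,1-q)$ and $q\in J=[\frac14,\frac34]$. The function
$$
m(\tau)=\int_J\partial_eu_T(\tau e)\,dq
$$
is increasing. By (6.4) and Jensen's inequality on dyadic sectors, $m(\tau)\ge-C\log(1/\tau)$. Hence there are $\rho_j\to0$ with $m(2\rho_j)-m(\rho_j)\le C$. For the approximations $u_j$ this gives
$$
\int_1^2\!\!\int_JD^2u_j(e,e)\,dq\,d\tau\le C. \tag{6.5}
$$

**Angular control.** Choose chords $\tau=\tau_j\in[1,2]$ on which $\int_JD^2u_j(e,e)\,dq\le C$ and $\int_JR_j\,dq\to0$. Apply Lemma 3.2 in the coordinates $(s,\tau)=(x_1,x_1+x_2)$. Since $e=\partial_\tau+q\partial_s$, on the chord we have
$$
\int_J\Big(\frac1h+\frac{(q-\kappa)^2}\theta\Big)dq\le C,\qquad\theta''\le R-2h(\kappa')^2. \tag{6.6}
$$

We claim that $\theta\ge c>0$ on $J'=[\frac13,\frac23]$. If not, positivity and almost concavity force $\theta\to0$ uniformly on $J$, along a subsequence. Integrating the second inequality against a bump function gives $\int_{J'}h(\kappa')^2\to0$. Since $\int_J1/h\le C$, it follows that $\int_{J'}|\kappa'|\to0$. So $\kappa$ is asymptotically constant on $J'$. But the first inequality gives $\int_{J}(q-\kappa)^2\,dq\to0$. This contradiction proves the claim.

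The whole Hessian of $u_j$ is therefore bounded in $L^1$ on this part of the chord. After subtracting an affine function, $u_j$ and $\nabla u_j$ are bounded there. By (6.5), $u_j$ is bounded in $L^1$ on the sector $\{1\le\tau\le2,\ q\in J'\}$. By convexity it is bounded on a disc. Proposition 5.1 gives $u_j\rightsquigarrow u_E$, which proves the first claim.

**The uniform bound.** We have $|u_T-l_\rho|\le C\rho$ at interior points with $\rho/4\le\tau\le\rho$. Otherwise, choose the approximations $u_j$ to be accurate also at the offending points, and contradict Proposition 4.1(c). Hence $|l_\rho-l_{\rho/2}|\le C\rho$ on $Q_\rho$. Summing over dyadic scales proves the second claim. ∎

## 7. The Calabi energy does not concentrate

Put $\sigma=\sigma(t)=\sqrt{T-t}$. This is the parabolic scale in moment coordinates.

**Proposition 7.1.** *For every $K>0$, we have $\int_{Q_{K\sigma(t)}}S(t)^2\,dx\to0$ as $t\to T$.*

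*Proof.* **Step 1: the velocity varies slowly.** Put
$$
V(t)=\frac{u(t)-u_T}{T-t}=\frac1{T-t}\int_t^TS(s)\,ds .
$$
The norm $\Lambda(t)=\|S(t)\|_2$ decreases to a limit $\Lambda_*$, and $\|V(t)\|_2\le\Lambda(t)$. For $t<t'<T$, convexity of $\mathcal M$ gives
$$
\Lambda_*^2(t'-t)\le\mathcal M(u(t))-\mathcal M(u(t'))\le\langle S(t),u(t)-u(t')\rangle .
$$
Letting $t'\to T$ gives $\langle S(t),V(t)\rangle\ge\Lambda_*^2$. Also $\partial_tV=(V-S)/(T-t)$. With $\epsilon(t)^2=2(\Lambda(t)^2-\Lambda_*^2)\to0$, we obtain
$$
\|S(t)-V(t)\|_2\le\epsilon(t),\qquad\|V(t')-V(t)\|_2\le\epsilon(t)\log\frac{T-t}{T-t'} . \tag{7.1}
$$

**Step 2: the velocity is almost convex.** By (6.3), $\|u(t)^\rho-u_T^\rho\|_2\le C\sigma^2/\rho^2$. So Proposition 6.1 gives
$$
u(t_j)^{\rho_j}\rightsquigarrow u_E\quad\text{whenever }\rho_j\to0\text{ and }\rho_j/\sigma(t_j)\to\infty. \tag{7.2}
$$
Arguing by contradiction with Proposition 4.1(c), we find $K_0$ such that $|u(t)-l_\rho|\le C\rho$ on $\{\rho/9\le\tau\le\rho\}$ whenever $K_0\sigma\le\rho\le1/K_0$.

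We may fix $K\ge K_0$, and constants may now depend on $K$. For $t$ near $T$, put $\rho=K\sigma$ and $U=(u(t)-l_\rho)/\sigma^2$. Then $U$ is convex, and
$$
|U-V|\le\frac C\sigma\ \text{ and }\ U\ge-\frac C\sigma\ \text{ on }Q_\rho,\qquad |U|\le\frac C\sigma\ \text{ on }\{\rho/9\le\tau\le\rho\}. \tag{7.3}
$$
The first bound is Proposition 6.1. The second follows from the third by convexity along rays.

**Step 3: equi-integrability.** Fix $\delta\in(0,2)$. Let $H(t)$ be the least $H\ge0$ with
$$
\|(V(t)-H)_+\|_{L^2(Q_{K\sigma(t)})}\le\delta .
$$
We claim that $H(t)\sigma(t)$ is bounded as $t\to T$. By (7.3), $H$ is locally bounded in $t$. Define the earlier time $t^-$ by $\sigma(t^-)=4\sigma(t)$. It suffices to show that $H(t^-)\ge H(t)/2$ whenever $t$ is near $T$ and $H(t)\sigma(t)$ is large. Indeed, this gives
$$
H(t)\sigma(t)\le\max\{C,\tfrac12H(t^-)\sigma(t^-)\}.
$$

Suppose instead that, along a sequence $t\to T$, the number $H=H(t)$ satisfies $H\sigma\to\infty$ and $H(t^-)<H/2$. By (7.1), in $L^2(Q_\rho)$ we have
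$$
\|(V-H)_+\|=\delta,\qquad\|(V-H/2)_+\|\le\delta+o(1).
$$
Now $|U-V|=o(H)$, and $\{V>H/4\}$ has area $O(H^{-2})$. So replacing $V$ by $U$ changes both norms by $o(1)$. On the set $Z=Q_\rho\cap\{U>3H/4\}$ we have $(U-H/2)_+^2-(U-H)_+^2\ge H^2/16$. Let $g=(U-H)_+$ on $Q_\rho$, extended by zero. Then
$$
\|g\|_2\to\delta,\qquad|Z|=o(H^{-2}). \tag{7.4}
$$
By (7.3), $Z\subset Q_{\rho/9}$, the function $g$ is convex on $Q$, and $U(0)>H$.

Let $W$ be the largest convex function on $P$ with $W\le U$ and $W(0)\le H$. It is continuous. Along each ray from $0$, it follows the tangent line from the point $(0,H)$ to the graph of $U$, and it equals $U$ beyond the point of tangency.

Let $x^*$ be the point of such a ray in $Q_\rho$ where $U=3H/4$. The tangent line to $U$ at $9x^*$ has value at $0$ at most
$$
\tfrac18\big(9\cdot\tfrac34H-U(9x^*)\big)\le\tfrac{27}{32}H+o(H)<H .
$$
So the tangency occurs before $9x^*$. Hence $f=U-W\ge0$ satisfies $\{f>0\}\subset9Z\subset Q_\rho$.

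By convexity $W\le H$ on $Q_\rho$, so $f\ge g$. By (7.3), on $\{f>0\}$ we also have $W\ge-H$, $|f-g|\le2H$ and $|V-g|\le2H$. This set has area $o(H^{-2})$. Therefore (7.1) and (7.4) give $\int Sf\to\delta^2$. Applying Lemma 3.1 to $\sigma^2f$, we get
$$
\int_{\partial Q}g\le\int_{\partial P}f\le\frac{2\,|9Z|}{\sigma^2}+\int_PSf=\delta^2+o(1).
$$

On the other hand, $g$ is nonnegative and convex on $Q$ with compact support. So it is nonincreasing in each variable, and $g(x_1,x_2)^2\le g(x_1,0)\,g(0,x_2)$. Integrating gives $2\|g\|_2\le\int_{\partial Q}g$. Thus $2\delta\le\delta^2$, contradicting $0<\delta<2$. The claim is proved.

**Step 4: conclusion.** Consider the functions $\hat V_t(x)=\sigma V(t)(\sigma x)$ on $Q_K$. They are bounded below by (7.3). By Step 3, applied for every $\delta$, their squares are equi-integrable. They are also differences of convex functions that are bounded in $L^2(Q_K)$, so any sequence has an almost everywhere convergent subsequence. Hence they are precompact in $L^2(Q_K)$ as $t\to T$.

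By (7.1), we can choose $t'>t$ with $\sigma(t')/\sigma(t)\to0$ so slowly that $\|V(t)-S(t')\|_2\to0$. By (7.2), $u(t')^{\sigma(t)}\rightsquigarrow u_E$. By Proposition 4.1(a), its scalar curvature $\sigma S(t')(\sigma x)$ tends to $0$ as a distribution on $Q^\circ$. So $\hat V_t\to0$ as a distribution, and therefore in $L^2(Q_K)$. Now (7.1) finishes the proof. ∎

## 8. Proof of Theorem A in the toric case

Suppose that (1.1) holds. We first show that suitable potentials $u_j$ for $\omega(t_j)$ satisfy, at every vertex,
$$
u_j^{\rho_j}\rightsquigarrow u_E\quad\text{for every sequence }\rho_j\to0. \tag{8.1}
$$

**Finite time.** Put $u_j=u(t_j)$ and $\sigma_j=\sigma(t_j)$. By Proposition 7.1, we can choose $K_j\to\infty$ so slowly that $K_j^2\sigma_j\to0$ and $\int_{Q_{K_j^2\sigma_j}}S_j^2\to0$. Scales $\rho_j\ge K_j\sigma_j$ are covered by (7.2). Smaller scales are covered by Proposition 5.2, applied to $u_j^{K_j\sigma_j}$.

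**Infinite time, with an extremal metric.** By [Ca] there is an extremal potential $u_*$ on $P$. Its scalar curvature $S_*$ is affine. The modified flow $u(t)+tS_*$ is the gradient flow of the convex functional $\mathcal M(u)-\int S_*u$, which $u_*$ minimizes. So it stays bounded in $L^2(P)$, that is, in Mabuchi distance. Its K-energy, and hence its entropy, is then bounded above. Also $\|S-S_*\|_2^2$ is nonincreasing and integrable in time, so it tends to $0$.

Put $u_j=u(t_j)+t_jS_*$, which changes $\omega(t_j)$ only by an automorphism. By (3.1),
$$
\int_P\big(\operatorname{tr}(a_jD^2u_*)+\operatorname{tr}(a_*D^2u_j)-4\big)=\int_P(S_j-S_*)(u_j-u_*)\to0 .
$$
Hence $u_j\to u_*$ locally uniformly on $P^\circ$, modulo affine functions. Since $u_*^\rho\rightsquigarrow u_E$ as $\rho\to 0$, statement (8.1) holds for $\rho_j\ge\bar\rho_j$, if $\bar\rho_j\to0$ sufficiently slowly. As $S_j\to S_*$ in $L^2$, Proposition 5.2 covers the smaller scales.

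**The contradiction.** In both cases Proposition 2.2 applies. So, along a subsequence, $p_j$ converges to a fixed point. Work at the corresponding vertex.

Normalize $u_j^\rho$ to have the same tangent plane as $u_E$ at $(1,1)$. By (8.1) and an argument by contradiction, there are $\rho_0,j_0$ such that the bounds of Proposition 4.1(b) and (c) hold on $\{1\le\tau\le2\}$, uniformly for $\rho\le\rho_0$ and $j\ge j_0$. This has two consequences.

* For each fixed $\rho\le\rho_0$ the normalizing affine functions are bounded, because $u_j$ is locally bounded on $P^\circ$. So the preimage of $Q_\rho$ contains a fixed neighbourhood of the fixed point. Hence $\tau(p_j)\to0$.
* Summing over dyadic annuli, the preimage of $Q_\rho$ has $\omega_j$-diameter at most $C\sqrt\rho$.

By the second point and (1.1), we may move $p_j$ by at most $c\lambda_j^{-1/2}$ so that
$$
R(p_j)\ge\lambda_j/2,\qquad \rho_j:=\tau(p_j)\ge c'/\lambda_j,\qquad\rho_j\to0 .
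$$
Pass to $u_j^{\rho_j}\rightsquigarrow u_E$. Now $p_j$ stays in a compact subset of $\mathbb C^2\setminus0$, near which the metrics are uniformly Euclidean. The maximum of $R$ is $\lambda_j\rho_j\ge c'$, and this number is bounded by Lemma 2.1(b).

So $Rm$ and $\nabla Rm$ are bounded, and $R\ge c'/4$ on a ball of fixed radius about $p_j$. This ball contains a point lying over a fixed compact subset of $Q^\circ$.

On compact subsets of $Q^\circ$, Proposition 4.1(a) gives $a_j\to\operatorname{diag}(x_1,x_2)$ uniformly. The bounds on $Rm$ and $\nabla Rm$ bound $a_j$ in $C^3$ there. So the convergence holds in $C^2$, and $R\to0$ uniformly on these sets. This contradicts $R\ge c'/4$. Thus (1.1) is impossible, and Theorem A is proved. ∎

## References

[A] M. Abreu, *Kähler geometry of toric varieties and extremal metrics*, Internat. J. Math. 9 (1998).

[BDL] R. Berman, T. Darvas, C. H. Lu, *Convexity of the extended K-energy and the large time behavior of the weak Calabi flow*, Geom. Topol. 21 (2017).

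[Ca] E. Calabi, *Extremal Kähler metrics*, in Seminar on Differential Geometry (1982); *II*, in Differential Geometry and Complex Analysis (1985).

[CaC] E. Calabi, X. X. Chen, *The space of Kähler metrics II*, J. Differential Geom. 61 (2002).

[Ch] X. X. Chen, *Calabi flow in Riemann surfaces revisited: a new point of view*, IMRN (2001).

[CC] X. X. Chen, J. Cheng, *On the constant scalar curvature Kähler metrics I*, J. Amer. Math. Soc. 34 (2021).

[CH1] X. X. Chen, W. He, *On the Calabi flow*, Amer. J. Math. 130 (2008).

[CH2] X. X. Chen, W. He, *The Calabi flow on toric Fano surfaces*, Math. Res. Lett. 17 (2010).

[CHS] X. X. Chen, H. Huang, L. Sheng, *The interior regularity of the Calabi flow on a toric surface*, arXiv:1302.1627.

[Chr] P. Chruściel, *Semi-global existence and convergence of solutions of the Robinson–Trautman (2-dimensional Calabi) equation*, Comm. Math. Phys. 137 (1991).

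[DK] J.-P. Demailly, J. Kollár, *Semi-continuity of complex singularity exponents and Kähler–Einstein metrics on Fano orbifolds*, Ann. Sci. ENS 34 (2001).

[D1] S. Donaldson, *Scalar curvature and stability of toric varieties*, J. Differential Geom. 62 (2002).

[D2] S. Donaldson, *Conjectures in Kähler geometry*, in Strings and Geometry (2004).

[D3] S. Donaldson, *Extremal metrics on toric surfaces: a continuity method*, J. Differential Geom. 79 (2008).

[FH] R. Feng, H. Huang, *The global existence and convergence of the Calabi flow on $\mathbb C^n/\mathbb Z^n+i\mathbb Z^n$*, arXiv:1210.2190.

[F] T. Frankel, *Fixed points and torsion on Kähler manifolds*, Ann. of Math. 70 (1959).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer.

[H] H. Huang, *On the extension of the Calabi flow on toric varieties*, arXiv:1101.0638.

[LWZ1] H. Li, B. Wang, K. Zheng, *Long-time existence of the Calabi flow on Kähler surfaces with bounded Sobolev constants*, arXiv:2610.05217.

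[LWZ2] H. Li, B. Wang, K. Zheng, *Calabi flow in the controlled Kähler cone*, arXiv:2611.19934.

[LZZ] H. Li, L. Zhang, K. Zheng, *Calabi flow with bounded $L^p$ scalar curvature*, arXiv:2312.05816.

[O] OpenAI, *A finite-time singularity of Calabi flow on projective space*, preprint (2026), github.com/openai/math.

[St] J. Streets, *The long time behavior of fourth order curvature flows*, Calc. Var. PDE 46 (2013).

[Sz] G. Székelyhidi, *Optimal test-configurations for toric varieties*, arXiv:0709.2687.
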